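\documentclass{amsart}
\usepackage{amsmath, amssymb}
\newtheorem{dfs}{Definition}[section]
\newtheorem{lms}[dfs]{Lemma}
\newtheorem{thms}[dfs]{Theorem}
\newtheorem{props}[dfs]{Proposition}
\newtheorem{cors}[dfs]{Corollary}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\Cu}{\mathrm{Cu}}

\begin{document}

\title{An embedding theorem for the Jiang-Su algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Jiang-Su algebra, stable rank one, Cuntz semigroup, tensor products}
\subjclass[2020]{Primary 46L35, Secondary 46L05, 46L80}

\begin{abstract}
We show that a unital C$^*$-algebra of stable rank one contains a unital copy of the Jiang-Su algebra $\ZZ$ if and only if it has no finite-dimensional representations. Neither simplicity, nuclearity nor comparison is assumed. In the separable case the embedding is unique up to approximate unitary equivalence exactly when strict comparison holds for full elements. For simple nuclear algebras, uniqueness is therefore equivalent to $\ZZ$-stability.

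The proof also shows that simple unital infinite-dimensional algebras of stable rank one are almost divisible. Together with a recent theorem on uniform property $\Gamma$, this implies that the tensor product of any two separable nuclear algebras of this kind is $\ZZ$-stable.
\end{abstract}

\maketitle

\section{Introduction}

The Jiang-Su algebra $\ZZ$ (\cite{js}) is the C$^*$-algebraic counterpart of the hyperfinite $\mathrm{II}_1$ factor. That factor embeds in every $\mathrm{II}_1$ factor, but $\ZZ$ is less accommodating: there is a simple unital infinite-dimensional nuclear C$^*$-algebra which contains no unital copy of it (\cite{dhtw}). Dadarlat and Toms found that matters improve in infinite tensor powers. They proved that $A^{\otimes\infty}$ is $\ZZ$-stable whenever $A$ is unital and separable and $A^{\otimes \infty}$ has a unital subhomogeneous subalgebra without characters (\cite{dt}). It has recently been shown that the absence of characters on $A$ is enough (\cite{oai1}). These theorems spend infinitely many tensor factors to produce a copy of $\ZZ$. We prove that in stable rank one a single factor already contains $\ZZ$, and that in the simple nuclear case two factors absorb it.

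Let $\mathcal{S}$ be the class of unital separable C$^*$-algebras of stable rank one which have no finite-dimensional representations. Consider two conditions on a member $B$ of $\mathcal{S}$:
\begin{enumerate}
\item[(i)] $B$ embeds unitally in every member of $\mathcal{S}$;
\item[(ii)] every unital endomorphism of $B$ is approximately inner.
\end{enumerate}
By Elliott's intertwining argument, at most one algebra satisfies both, up to isomorphism. The Jiang-Su algebra belongs to $\mathcal{S}$ and satisfies (ii) (\cite{js}, \cite{r04}). Our main theorem supplies (i).

\begin{thms}\label{main}
A unital C$^*$-algebra of stable rank one contains a unital copy of $\ZZ$ if and only if it has no finite-dimensional representations. In particular, $\ZZ$ is the only member of $\mathcal{S}$ satisfying (i) and (ii).
\end{thms}

\noindent
The condition on representations is clearly necessary, and the example of \cite{dhtw} shows that the condition on stable rank cannot be dropped. To our knowledge the theorem is new even for simple nuclear algebras. Its conclusion was known in real rank zero (Elliott and R{\o}rdam \cite{er}, building on \cite{pr}). In stable rank one it was known under further comparison and divisibility hypotheses on the Cuntz semigroup (\cite{rw}, \cite{rob}). Without such hypotheses, the closest results are the realisation of ranks and the solution of the Global Glimm Problem by Thiel \cite{th20} and by Antoine, Perera, Robert and Thiel \cite{aprt}, and the tracial results of Fu \cite{fu}. These yield small full elements, or elements of prescribed rank. An embedding of $\ZZ$ requires more: the unit must be divided in the order of the Cuntz semigroup, which need not be determined by ranks.

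Pagliero has shown that unital embeddings of $\ZZ$ need not be unique (\cite{pag}). Within $\mathcal{S}$ we can say exactly when they are. Say that $A$ has {\it strict comparison of full elements} if $x\leq y$ whenever $x,y\in\Cu(A)$, $y$ is full, and $(k+1)x\leq ky$ for some $k\in\mathbb{N}$. For simple $A$ this is the usual strict comparison.

\begin{thms}\label{unique}
Let $A\in\mathcal{S}$. All unital embeddings of $\ZZ$ into $A$ are approximately unitarily equivalent if and only if $A$ has strict comparison of full elements.
\end{thms}

\noindent
The Toms--Winter conjecture is now a theorem (\cite{th26}, \cite{ehsstw}, \cite{oai2}). Hence a simple nuclear member of $\mathcal{S}$ is $\ZZ$-stable if and only if it contains $\ZZ$ in only one way.

Both theorems rest on Proposition \ref{layers}. It cuts an element of the Cuntz semigroup into a decreasing sequence of layers, with a total error of one layer no matter how many layers there are. Taking every $k$th layer then divides the element approximately by $k$. We use this to find a dense subsemigroup of $\Cu(A)$ in which subtraction, division and refinement are all exact, and Robert's classification theorem \cite{rob} turns this algebraic structure into embeddings. The model for the layers is the corresponding decomposition in refinement monoids, as used in \cite{pr}. The tool which makes them available without projections is the existence of infima, discovered in \cite{aprt}.

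The class $\mathcal{S}$ contains the following algebras, many of which lie beyond the reach of classification (see Subsection \ref{examples}):
\begin{enumerate}
\item[(a)] simple unital infinite-dimensional AH algebras with diagonal connecting maps, whatever their dimension growth;
\item[(b)] crossed products by free minimal actions of $\mathbb{Z}^d$ on compact metric spaces, whatever their mean dimension;
\item[(c)] reduced C$^*$-algebras of countable acylindrically hyperbolic groups with no nontrivial finite normal subgroup.
\end{enumerate}

Along the way we prove that the simple members of $\mathcal{S}$ are almost divisible (Corollary \ref{almostdiv}), a property which fails for general simple C$^*$-algebras (\cite{rr}). This has a consequence for tensor products.

\begin{thms}\label{tensor}
Let $A,B\in\mathcal{S}$ be simple, with $A$ nuclear. Then $A\otimes B$ has strict comparison. If $B$ is also nuclear, then
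\[
A\otimes B\otimes\ZZ\cong A\otimes B.
\]
\end{thms}

\noindent
So for simple nuclear algebras of stable rank one, the infinite tensor power in the theorem of Dadarlat and Toms can be replaced by the tensor square. One factor is not enough (\cite{vil}), and without the hypothesis on stable rank no finite number of factors is enough (\cite{t07}). Elliott and Niu proved that the tensor square of the crossed product by a minimal homeomorphism is $\ZZ$-stable (\cite{en}); Theorem \ref{tensor} shows that no special structure is needed. Unlike Theorems \ref{main} and \ref{unique}, it depends on a recent preprint, namely the criterion of \cite{oai2} for uniform property $\Gamma$ which we state as Theorem \ref{gamma}.

Section 2 collects the facts we need about Cuntz semigroups. Section 3 constructs the layers, Section 4 develops the subsemigroup mentioned above, and Section 5 uses it to construct morphisms out of $\Cu(\ZZ)$. The three theorems are proved in Section 6, and Section 7 records what is left open.

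\section{Preliminaries and notation}

\subsection{Basic assumptions}
Homomorphisms preserve adjoints, representations are nonzero, and tensor products are minimal. We write $T(A)$ for the tracial states of $A$. For $\tau\in T(A)$ and positive $a$ we put $d_\tau(a)=\lim_n\tau(a^{1/n})$.

\subsection{The Cuntz semigroup}
Let $\Cu(A)$ be the ordered semigroup of Cuntz classes $[a]$ of positive elements of $A\otimes\mathcal{K}$. We write $x\ll y$ if every increasing sequence whose supremum dominates $y$ has a term dominating $x$. For instance, $[(a-\varepsilon)_+]\ll[a]$, and $x\ll x$ if $x$ is the class of a projection. We put $\infty x=\sup_n nx$. When $A$ is unital we write $u=[1_A]$, and call $x$ {\it full} if $u\leq nx$ for some $n$. In that case $y\leq\infty x$ for every $y$.

We use the following known facts.
\begin{enumerate}
\item[(C1)] Increasing sequences have suprema, every element is the supremum of a $\ll$-increasing sequence, and addition respects suprema and $\ll$ (\cite{cei}).
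\item[(C2)] If $x'\ll x\leq y$, then there is $z$ with $x'+z\leq y\leq x+z$ (\cite[Section 7]{rw}, \cite[Chapter 4]{apt}).
\item[(C3)] If $A$ has stable rank one, $z'\ll z$ and $x+z\leq y+z'$, then $x\leq y$. Consequently $x+z\ll y+z$ implies $x\ll y$ (\cite[Theorem 4.3]{rw}).
\item[(C4)] If $A$ is separable and has stable rank one, then any two elements have an infimum $x\wedge y$, and $(x\wedge y)+z=(x+z)\wedge(y+z)$ (\cite[Theorem 3.8]{aprt}).
\item[(C5)] If $A\in\mathcal{S}$ and $n\in\mathbb{N}$, then there is a full element $c$ with $nc\leq u$ (\cite[Theorem 9.1]{aprt}).
\item[(C6)] If $A$ is separable, then $\Cu(A)$ has a countable subset $\mathcal{B}$ such that whenever $x'\ll x$, some $b\in\mathcal{B}$ satisfies $x'\leq b\leq x$ (\cite{aps}).
\end{enumerate}
Two consequences of (C1) will be used without comment. If $x\ll y$, then $x\ll z\ll y$ for some $z$. If $x\ll y+nz$, then $x\ll y+nz'$ for some $z'\ll z$.

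We say that $\Cu(A)$ is {\it almost divisible} if, for all $x'\ll x$ and $k\in\mathbb{N}$, there is $y$ with $ky\leq x$ and $x'\leq(k+1)y$.

\subsection{Maps out of $\ZZ$}\label{cuz}
The semigroup $\Cu(\ZZ)$ is the disjoint union of $\{0,1,2,\dots\}$ and $(0,\infty]$ (\cite{pt}). We denote the elements of the second part by $\underline{t}$. Each part has its usual order and addition, and
\[
n+\underline{t}=\underline{n+t},\qquad \underline{t}\leq n\iff t\leq n,\qquad n\leq\underline{t}\iff n<t.
\]
Moreover $n\ll n$, and $\underline{r}\ll\underline{t}$ if and only if $r<t$. A {\it unital $\Cu$-morphism} $\Cu(\ZZ)\to\Cu(A)$ is a map which sends $1$ to $u$ and preserves $0$, addition, order, $\ll$ and suprema of increasing sequences.

\begin{thms}[{Robert, \cite[Theorems 1.0.1 and 3.2.2]{rob}}]\label{robert}
Let $A$ be a unital C$^*$-algebra of stable rank one. Every unital $\Cu$-morphism $\Cu(\ZZ)\to\Cu(A)$ is induced by a unital embedding $\ZZ\to A$. Two unital embeddings induce the same morphism if and only if they are approximately unitarily equivalent.
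\end{thms}

\section{Cutting an element into layers}

Throughout Sections 3--5 we fix $A\in\mathcal{S}$, and all elements belong to $\Cu(A)$.

\begin{lms}\label{inf}
If $x\leq Nc$, then $x\leq N(x\wedge c)$.
\end{lms}

\begin{proof}
By (C4), $N(x\wedge c)$ is the infimum of the elements $ix+(N-i)c$ for $0\leq i\leq N$. Each of them dominates $x$.
\end{proof}

If $x$ and $c$ were positive integers, we could write $x$ as a sum of several copies of $c$ followed by a smaller remainder. The next result imitates this. Each use of (C2) loses something, since it replaces an element by one way below it. We arrange that the loss at each step is paid for by the previous layer.

\begin{props}\label{layers}
Suppose that $x'\ll x\leq\infty c$. Then there is a sequence
\[
c=m_0\gg m_1\gg m_2\gg\cdots,
\]
with only finitely many nonzero terms, such that
\[
\sum_{i\geq1}m_i\leq x\qquad\text{and}\qquad x'\ll\sum_{i\geq0}m_i.
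\]
\end{props}

\begin{proof}
Choose $x'\ll y'\ll y\ll x$. Then $y\leq Nc$ for some $N$. It therefore suffices to prove the following by induction on $N$: whenever $y'\ll y\leq Nc$, there is a sequence as above with $\sum_{i\geq1}m_i\leq y$ and $y'\leq\sum_{i\geq0}m_i$. For $N=0$, take $m_i=0$ for all $i\geq1$.

Let $N\geq1$, choose $y'\ll y''\ll y$, and put $\ell=y\wedge c$. Lemma \ref{inf} gives $y\leq N\ell$, so there is $m_1\ll\ell$ with $y''\leq Nm_1$. By (C2) there is $s$ such that
\[
m_1+s\leq y\leq\ell+s.
\]
Put $r=s\wedge(N-1)m_1$. By (C4),
\[
\ell+r=(\ell+s)\wedge\bigl(\ell+(N-1)m_1\bigr)\geq y\wedge Nm_1\geq y''.
\]
Hence $y'\ll c+r$, and there is $r'\ll r$ with $y'\leq c+r'$.

Now apply the inductive hypothesis to $r'\ll r\leq(N-1)m_1$. It gives $m_1\gg m_2\gg\cdots$ with $\sum_{i\geq2}m_i\leq r$ and $r'\leq\sum_{i\geq1}m_i$. We conclude that
\[
\sum_{i\geq1}m_i\leq m_1+s\leq y\qquad\text{and}\qquad y'\leq c+r'\leq\sum_{i\geq0}m_i.\qedhere
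\]
\end{proof}

\begin{cors}\label{two}
Suppose that $x'\ll x\leq\infty c$.
\begin{enumerate}
\item[(i)] For each $k\in\mathbb{N}$ there is $w$ with $kw\leq x$ and $x'\ll kw+kc$.
\item[(ii)] There are $a\ll b\leq x$ with $b\leq a+c$ and $x'\ll a+2c$.
\end{enumerate}
\end{cors}

\begin{proof}
Take $(m_i)$ as in Proposition \ref{layers}. For (i), put $w=\sum_{j\geq1}m_{jk}$. The sequence is decreasing, so
\[
km_{(j+1)k}\leq m_{jk+1}+\dots+m_{(j+1)k}\qquad\text{and}\qquad m_{jk}+\dots+m_{jk+k-1}\leq km_{jk}.
\]
Sum these inequalities over $j\geq0$. For (ii), put $a=\sum_{i\geq2}m_i$ and $b=\sum_{i\geq1}m_i$. Then $a\ll b$ because $m_{i+1}\ll m_i$ for every $i$, and the other assertions follow from $m_1\leq m_0=c$.
\end{proof}

Full elements will serve as our error terms. The next lemma says that they can be handled like positive real numbers.

\begin{lms}\label{full}
Let $c$ and $d$ be full.
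\begin{enumerate}
\item[(i)] There is a full element $c'\ll c$, and $c\wedge d$ is full.
\item[(ii)] For each $k\in\mathbb{N}$ there is a full element $f$ with $kf\ll c$.
\item[(iii)] There is a sequence $(c_n)_{n\geq0}$ of full elements such that $2c_{n+1}\leq c_n$ and every full element dominates some $c_n$.
\end{enumerate}
\end{lms}

\begin{proof}
(i) Since $u\ll u\leq nc$ for some $n$, there is $c'\ll c$ with $u\leq nc'$. Since $c'\ll\infty d$, we have $c'\leq Nd$ for some $N$. Lemma \ref{inf} gives $c'\leq N(c\wedge d)$.

(ii) Keep $c'$ and $n$ as above, and use (C5) to find a full $e$ with $2nke\leq u$. Corollary \ref{two}(i) gives $w$ with $kw\leq c$ and $c'\leq kw+ke$. Then
\[
2u\leq2nc'\leq2nkw+u,
\]
so $u\leq2nkw$ by (C3). Thus $w$ is full, and we may take any full $f\ll w$.

(iii) By (i) and (C6), there is a sequence $(b_n)$ of full elements such that every full element dominates some $b_n$. Put $c_0=b_0$, and choose full elements with $2c_{n+1}\leq c_n\wedge b_{n+1}$.
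\end{proof}

We fix such a sequence $(c_n)$. Note that $\sum_{m>n}c_m\leq c_n$, and that every tail of the sequence has the same properties.

\section{Thin elements}

Write $x\prec y$ if $x+c\leq y$ for some full $c$.

\begin{dfs}
An element $x$ is {\em thin} if $x\ll x+c$ for every full $c$. We let $V$ be the set of thin elements $x$ such that $x'\prec x$ whenever $x'\ll x$.
\end{dfs}

Taking $x'=0$ shows that the elements of $V$ are full. If $x$ is thin and $c$ is full, then $x\leq x'+c$ for some $x'\ll x$. Thinness thus expresses that $x$ has negligible boundary. It is an analogue, for the Cuntz order, of the small boundary property in dynamics and of the vanishing of tracial oscillation studied in \cite{fu}.

\begin{lms}\label{thin}
\leavevmode
\begin{enumerate}
\item[(i)] The elements $0$ and $u$ are thin. The set of thin elements and the set $V$ are closed under addition.
\item[(ii)] If $z$ is thin and $x+z\leq y+z$, then $x\leq y+c$ for every full $c$.
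\item[(iii)] If $x\in V$ and $x\leq y+c$ for every full $c$, then $x\leq y$. In particular, addition in $V$ is cancellative.
\item[(iv)] Suppose that for every full $c$ there is $x'\ll x+c$ with $x\leq x'+c$. Then $x$ is thin.
\end{enumerate}
\end{lms}

\begin{proof}
(i) The first assertion is clear. If $x,y$ are thin and $2d\leq c$ with $d$ full, then $x+y\ll x+y+2d\leq x+y+c$. If $x,y\in V$ and $z\ll x+y$, then $z\leq x'+y$ for some $x'\ll x$, and $x'\prec x$ gives $z\prec x+y$.

(ii) For $x'\ll x$ we have $x'+z\ll x+z+c\leq y+c+z$. So $x'\leq y+c$ by (C3).

(iii) Let $x'\ll x$. Choose full elements $c'\ll c$ with $x'+c\leq x$. Then $x'+c\leq y+c'$, so $x'\leq y$ by (C3). Cancellation follows from this and (ii).

(iv) Given a full $c$, choose full elements $d\ll e$ with $2e\leq c$, and apply the hypothesis to $d$. This gives $x\leq x'+d\ll x+d+e\leq x+c$.
\end{proof}

\begin{lms}\label{dense}
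If $a\ll b$ and $c$ is full, then there is $z\in V$ with $a\leq z\leq b+c$.
\end{lms}

\begin{proof}
Passing to a tail of $(c_n)$, assume that $c_0\leq c$. Put $a_0=a$ and $b_0=b$. Suppose that $a_{n-1}\ll b_{n-1}$ have been chosen. Take a full $f_n$ with $3f_n\ll c_n$, and apply Corollary \ref{two}(ii) to
\[
a_{n-1}+3f_n\ll b_{n-1}+c_n\leq\infty f_n.
\]
We obtain $a_n\ll b_n\leq b_{n-1}+c_n$ with $b_n\leq a_n+f_n$ and $a_{n-1}+3f_n\ll a_n+2f_n$. By (C3),
\[
a_{n-1}+f_n\ll a_n.
\]

Put $z=\sup_na_n$. For $m>n$ we have $a_m\leq b_m\leq b_n+c_{n+1}+\dots+c_m$, so $z\leq b_n+c_n$. With $n=0$ this gives $a\leq z\leq b+c$. With $n\geq1$ it gives $a_n\ll z\leq a_n+2c_n$, so $z$ is thin by Lemma \ref{thin}(iv). Finally, if $z'\ll z$, then $z'\leq a_n\prec z$ for some $n$. Hence $z\in V$.
\end{proof}

\begin{lms}\label{step}
Let $x$ be thin, let $x\prec y$ and $y'\ll y$, let $c$ be full, and let $k\in\mathbb{N}$. Then there is $z\in V$ such that
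\[
x+kz\prec y\qquad\text{and}\qquad y'\leq x+kz+c.
\]
If $y$ is thin, the same holds with $y'=y$.
\end{lms}

\begin{proof}
Choose full elements $d'\ll d$ with $x+(k+2)d\leq y$ and $(2k+2)d\leq c$. Since $x$ is thin, $x+(k+1)d'\ll x+(k+2)d$. So (C2) gives $r$ with
\[
x+(k+1)d'+r\leq y\leq x+(k+2)d+r.
\]
Choose $r'\ll r$ with $y'\leq x+(k+2)d+r'$. By Corollary \ref{two}(i), there are $w'\ll w$ with $kw\leq r$ and $r'\leq kw'+kd$. By Lemma \ref{dense}, there is $z\in V$ with $w'\leq z\leq w+d'$. Then
\[
x+kz+d'\leq y\qquad\text{and}\qquad y'\leq x+kz+(2k+2)d,
\]
as required.

If $y$ is thin, choose a full $e$ with $2e\leq c$, and then $y'\ll y$ with $y\leq y'+e$. Apply the above with $e$ in place of $c$.
\end{proof}

\begin{cors}\label{almostdiv}
Let $x$ be full, $x'\ll x$ and $k\in\mathbb{N}$. Then there is $y$ with $ky\leq x$ and $x'\leq(k+1)y$. In particular, $\Cu(A)$ is almost divisible if $A$ is simple.
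\end{cors}

\begin{proof}
Since $0\prec x$, Lemma \ref{step} gives $y_0\in V$ with $ky_0\prec x$. Apply the lemma again, with the thin element $ky_0$ and the error term $y_0$. We get $z\in V$ with $k(y_0+z)\leq x$ and $x'\leq k(y_0+z)+y_0$. Put $y=y_0+z$.
\end{proof}

We can now remove the error term altogether.

\begin{props}\label{divide}
Let $x\prec y$ be thin elements and let $k\in\mathbb{N}$. Then there is $z\in V$ such that
\[
x+kz\leq y\leq x+kz+c\quad\text{for every full }c.
\]
If $y\in V$, then $x+kz=y$.
\end{props}

\begin{proof}
Applying Lemma \ref{step} repeatedly, choose $z_1,z_2,\ldots\in V$ whose partial sums $Z_n=z_1+\dots+z_n$ satisfy
\[
x+kZ_n\prec y\leq x+kZ_n+c_n.
\]
This is possible because each $x+kZ_n$ is thin. The element $z=\sup_nZ_n$ satisfies the required inequalities.

To see that $z\in V$, put $t_n=\sum_{m>n}z_m$. Then $x+kZ_n+t_n\leq y\leq x+kZ_n+c_n$, so $t_n\leq2c_n$ by Lemma \ref{thin}(ii). Thus $Z_n\leq z\leq Z_n+2c_n$ with $Z_n$ thin, and $z$ is thin by Lemma \ref{thin}(iv). If $z'\ll z$, then $z'\leq Z_n\prec z$ for some $n$. The last assertion follows from Lemma \ref{thin}(iii).
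\end{proof}

In particular, every element of $V$ is divisible in $V$ by every $k\in\mathbb{N}$. Also, if $x\prec y$ in $V$, then $y=x+z$ for some $z\in V$.

\begin{props}\label{refine}
If $a_1+\dots+a_m=b_1+\dots+b_n$ with all terms in $V$, then there are $z_{ij}\in V$ with $a_i=\sum_jz_{ij}$ and $b_j=\sum_iz_{ij}$.
\end{props}

\begin{proof}
The cases $m=1$ and $n=1$ are trivial. The general case follows from the case $m=n=2$ by grouping terms and using induction. So let $a_1+a_2=b_1+b_2$. The elements $w=a_1\wedge b_1$ and $e=a_2\wedge b_2$ are full, and (C4) gives
\[
w+b_2=(a_1+b_2)\wedge(a_1+a_2)=a_1+e.
\]
Choose full elements $d\ll d_1$ with $3d_1\leq e$. Since $a_1$ is thin, $a_1+2d\ll w+b_2$. Hence $a_1+2d\ll w'+b_2$ for some $w'\ll w$. Lemma \ref{step} gives $z_{11}\in V$ with $z_{11}\prec w$ and $w'\leq z_{11}+d$. By (C3), $a_1+d\leq z_{11}+b_2$.

We thus have $z_{11}\prec a_1$, $z_{11}\prec b_1$ and $a_1\prec z_{11}+b_2$. Proposition \ref{divide} provides $z_{12},z_{21},z_{22}\in V$ with
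\[
a_1=z_{11}+z_{12},\qquad b_1=z_{11}+z_{21},\qquad z_{11}+b_2=a_1+z_{22}.
\]
Cancellation in $V$ gives $b_2=z_{12}+z_{22}$, and then $a_2=z_{21}+z_{22}$.
\end{proof}

\section{An existence result}

\begin{dfs}
A {\em scale} on $g\in V$ is an additive map $s:\mathbb{Q}_{>0}\to V$ such that $s(1)=g$ and every full element dominates some $s(t)$.
\end{dfs}

Scales are increasing functions. The sum of a scale on $g$ and a scale on $h$ is therefore a scale on $g+h$. If $s$ is a scale and $q\in\mathbb{Q}_{>0}$, then $t\mapsto s(qt)$ is a scale on $s(q)$.

\begin{props}\label{scale}
Every element of $V$ has a scale.
\end{props}

\begin{proof}
Let $g\in V$ and let $c$ be full. We claim that for all large $N$ there is $h\in V$ with $Nh=g$ and $h\leq c$.

By Lemma \ref{step} we may shrink $c$ and assume that $c\in V$. Since $g\ll g+c\leq\infty c$, we have $g\prec Nc$ for all large $N$. Write $Nc=g+r$ with $r\in V$. Proposition \ref{refine} gives decompositions $c=g_i+r_i$ in $V$, for $1\leq i\leq N$, with $g=\sum_ig_i$. Refining these $N$ decompositions one after another, we find a finite decomposition $c=\sum_jd_j$ in $V$ such that each $g_i$ is the sum of a subfamily of the $d_j$. Thus $g=\sum_jn_jd_j$ with $0\leq n_j\leq N$. Write $d_j=Ne_j$ with $e_j\in V$. Then $h=\sum_jn_je_j$ proves the claim.

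Put $h_0=g$. Using the claim, choose integers $N_n$ divisible by $n$ and elements $h_n\in V$ with $N_nh_n=h_{n-1}$ and $h_n\leq c_n$. The formula
\[
s\Bigl(\frac{j}{N_1\cdots N_n}\Bigr)=jh_n
\]
defines a scale on $g$.
\end{proof}

By Proposition \ref{divide}, applied to $0\prec u$ with $k=1$, we may fix $v\in V$ such that
\begin{equation}\label{softunit}
v\leq u\leq v+c\quad\text{for every full }c.
\end{equation}

\begin{thms}\label{morphism}
For every scale $s$ on $v$ there is a unital $\Cu$-morphism $\sigma:\Cu(\ZZ)\to\Cu(A)$ such that $\sigma(\underline{t})=s(t)$ for all $t\in\mathbb{Q}_{>0}$.
\end{thms}

\begin{proof}
For $t\in(0,\infty]$ put
\[
x_t=\sup\{s(r):r\in\mathbb{Q}_{>0},\ r<t\}.
\]
Define $\sigma(n)=nu$ and $\sigma(\underline{t})=x_t$. If $t$ is rational, then $x_t\leq s(t)\leq x_t+s(\delta)$ for every rational $\delta\in(0,t)$. Since $s$ is a scale, Lemma \ref{thin}(iii) gives $x_t=s(t)$.

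The map $t\mapsto x_t$ is additive and increasing. By (\ref{softunit}) we have $s(1)\leq u\leq s(1+\delta)$ for all rational $\delta>0$. It follows that $x_t\leq nu$ for $t\leq n$, and that $nu\leq x_t$ for $n<t$. It also follows that
\[
s(1+r)\leq u+s(r)\leq s(1+r+\delta)
\]
for all positive rationals $r$ and $\delta$, whence $u+x_t=x_{1+t}$. So $\sigma$ preserves order and addition.

If $r<t$, choose rationals $r<p<q<t$. Since $s(p)$ is thin and $s(q-p)$ is full, we have $x_r\leq s(p)\ll s(q)\leq x_t$. Every other instance of $\ll$ in $\Cu(\ZZ)$ has an integer on one side, and is preserved because $nu\ll nu$.

Finally, an increasing sequence with supremum $n$ is eventually constant, while one with supremum $\underline{t}$ eventually dominates $\underline{r}$ for each $r<t$. Hence $\sigma$ preserves suprema.
\end{proof}

\section{Embeddings and tensor products}

\subsection{Proof of Theorem \ref{main}}

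\begin{proof}
Since $\ZZ$ is simple and infinite-dimensional, no algebra containing it unitally has a finite-dimensional representation.

Conversely, let $A$ be unital, of stable rank one, and without finite-dimensional representations. We first reduce to the separable case. For each $n$, consider the closed ideal generated by the values on $A$ of the standard polynomial of degree $2n$. The irreducible representations of the quotient have dimension at most $n$, so the quotient is zero. Finitely many elements of $A$ witness that the ideal contains $1_A$. The witnesses for all $n$ generate a separable unital subalgebra with no finite-dimensional representations. By adjoining invertible approximants to a countable dense set, and repeating this countably many times, we enlarge it to a separable subalgebra of stable rank one.

We may thus assume that $A\in\mathcal{S}$. By Proposition \ref{scale} the element $v$ has a scale. Theorem \ref{morphism} gives a unital $\Cu$-morphism $\Cu(\ZZ)\to\Cu(A)$, and Theorem \ref{robert} lifts it to a unital embedding.
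\end{proof}

\subsection{Proof of Theorem \ref{unique}}

\begin{proof}
Suppose that $A$ has strict comparison of full elements, and let $\sigma_1,\sigma_2$ be unital $\Cu$-morphisms $\Cu(\ZZ)\to\Cu(A)$. Given $0<r<t$, choose positive integers $k,j$ with $(k+1)r\leq j<kt$. Then
\[
(k+1)\sigma_1(\underline{r})\leq ju\leq k\sigma_2(\underline{t}).
\]
So $\sigma_2(\underline{t})$ is full and $\sigma_1(\underline{r})\leq\sigma_2(\underline{t})$. Taking the supremum over $r$ and using symmetry, we get $\sigma_1=\sigma_2$. Theorem \ref{robert} now gives uniqueness.

For the converse, suppose that all unital embeddings of $\ZZ$ into $A$ are approximately unitarily equivalent. By Theorems \ref{morphism} and \ref{robert}, the element $v$ has only one scale.

\vspace{2mm}\noindent
{\bf Claim 1:} Every $g\in V$ has only one scale.

\vspace{1mm}\noindent
{\it Proof of claim.} Suppose first that $g\prec v$. Write $v=g+r$ with $r\in V$, and fix a scale on $r$. Adding it to two scales on $g$ gives two scales on $v$. These coincide, so the two scales on $g$ coincide by cancellation.

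Now let $s$ and $s'$ be scales on an arbitrary $g\in V$. Choose $N$ so large that $s(1/N)\prec v$ and $s'(1/N)\prec v$. Apply Proposition \ref{refine} to the equation $Ns(1/N)=Ns'(1/N)$. We get $z_{ij}\in V$, for $1\leq i,j\leq N$, with every row summing to $s(1/N)$ and every column summing to $s'(1/N)$. Choose a scale $\rho_{ij}$ on each $z_{ij}$. For each $i$, both $\sum_j\rho_{ij}$ and $t\mapsto s(t/N)$ are scales on $s(1/N)$, so they agree by the first case. Summing over $i$ gives $s=\sum_{i,j}\rho_{ij}$. Using columns instead gives $s'=\sum_{i,j}\rho_{ij}$. \hfill$\Box$

\vspace{2mm}\noindent
{\bf Claim 2:} If $a,b\in V$ and $Ma=Mb$ for some $M\in\mathbb{N}$, then $a=b$.

\vspace{1mm}\noindent
{\it Proof of claim.} Let $s_a$ and $s_b$ be scales on $a$ and $b$. Then $t\mapsto s_a(Mt)$ and $t\mapsto s_b(Mt)$ are scales on the same element. They agree by Claim 1. Evaluate at $t=1/M$. \hfill$\Box$

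\vspace{2mm}
Now let $(k+1)x\leq ky$ with $y$ full. Put $M=k+1$, so that $Mx+y\leq My$. Let $x'\ll x''\ll x$, and choose a full $d$ with $(2M+1)d\ll y$. There is $y'\ll y$ with
\[
Mx''+(2M+1)d\ll My'.
\]
Lemmas \ref{dense} and \ref{step} give $a,b\in V$ with $x'\leq a\leq x''+d$, $b\leq y$ and $y'\leq b+d$. Then
\[
Ma+(M+1)d\ll Mb+Md,
\]
so $Ma\prec Mb$ by (C3). By Proposition \ref{divide} there is $z\in V$ with $Ma+Mz=Mb$. Claim 2 gives $a+z=b$, and hence $x'\leq a\leq b\leq y$. As $x'\ll x$ was arbitrary, $x\leq y$.
\end{proof}

\subsection{Tracial absorption}
Following Hirshberg and Orovitz \cite{ho}, call a simple unital C$^*$-algebra $C\ncong\mathbb{C}$ {\it tracially $\ZZ$-absorbing} if the following holds. For every $k\in\mathbb{N}$, every nonzero $c\in C_+$ and every finite subset of $C$, there are completely positive contractive order zero maps $\psi:\mathrm{M}_k\to C$ which satisfy $1-\psi(1)\precsim c$ and commute with the given subset to within any prescribed tolerance. Such an algebra has strict comparison, and it is $\ZZ$-stable if it is separable and nuclear (\cite[Theorems 3.3 and 4.1]{ho}).

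For a unital C$^*$-algebra $A$ with $T(A)\neq\emptyset$, consider the following weaker condition.
\begin{enumerate}
\item[(M)] For every $k\in\mathbb{N}$, finite $F\subseteq A$ and $\varepsilon>0$, there is a completely positive contractive order zero map $\phi:\mathrm{M}_k\to A$ such that $\|[\phi(m),f]\|\leq\varepsilon\|m\|$ for $m\in \mathrm{M}_k$ and $f\in F$, and $\tau(1-\phi(1))<\varepsilon$ for all $\tau\in T(A)$.
\end{enumerate}
For separable nuclear algebras without finite-dimensional representations, (M) is equivalent to uniform property $\Gamma$ (\cite[Section 4]{cetw}).

The next proof moves multiplicities from one tensor factor to the other, as R{\o}rdam did for UHF factors in \cite{r92}.

\begin{props}\label{trade}
Let $A$ and $B$ be simple unital infinite-dimensional C$^*$-algebras. Suppose that $A$ is exact, has a trace and satisfies (M), and that $\Cu(B)$ is almost divisible. Then $A\otimes B$ is tracially $\ZZ$-absorbing.
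\end{props}

\begin{proof}
Let $k\in\mathbb{N}$ and a nonzero $c\in(A\otimes B)_+$ be given. By Kirchberg's slice lemma (\cite[Lemma 4.1.9]{r02}), there are nonzero positive contractions $a\in A$ and $b\in B$ with $a\otimes b\precsim c$. Choose $y\ll[b]$ and $N\in\mathbb{N}$ with $[1_B]\leq Ny$. Put $\gamma=\min_{\tau\in T(A)}\tau(a)>0$.

Let $F\subseteq A$ be a finite set of contractions, and let $0<\delta<1/2$. Take $\phi$ as in (M) with $\varepsilon=\delta\gamma/N$. Put $e=1-\phi(1)$ and $x=[(e-2\delta)_+]$.

Let $d$ be a normalised dimension function on $A$. Its regularisation $g\mapsto\lim_{\eta\to0}d((g-\eta)_+)$ is a lower semicontinuous dimension function (\cite[Section 4]{r92}). It therefore equals $d_\tau$ for some $\tau\in T(A)$, since quasitraces on $A$ are traces (\cite{haa}). We get
\[
Nd(x)\leq Nd_\tau((e-\delta)_+)\leq N\tau(e)/\delta<\gamma\leq d_\tau(a)\leq d([a]).
\]
As $[a]$ is full and this holds for every $d$, there is $M\in\mathbb{N}$ with $(M+1)Nx\leq M[a]$ (\cite[Proposition 2.1]{opr}).

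By almost divisibility, there is $z\in\Cu(B)$ with $Mz\leq[b]$ and $y\leq(M+1)z$. The tensor product of Cuntz classes is additive and order-preserving in each variable, so
\[
x\otimes[1_B]\leq(M+1)N(x\otimes z)\leq M([a]\otimes z)\leq[a]\otimes[b]\leq[c].
\]

Let $\psi$ be the order zero map obtained by applying the function $t\mapsto\min\{t/(1-2\delta),1\}$ to $\phi$. Then $\|\psi-\phi\|\leq2\delta$, and $1-\psi(1)$ is a positive multiple of $(e-2\delta)_+$. The map $m\mapsto\psi(m)\otimes1_B$ therefore has defect dominated by $c$. It commutes with $1_A\otimes B$, and with $F\otimes1_B$ up to $5\delta\|m\|$. Since $F$ and $\delta$ are arbitrary, the proof is complete.
\end{proof}

\subsection{Proof of Theorem \ref{tensor}}
Fix a free ultrafilter $\omega$. The uniform tracial ultrapower $A^\omega$ is the quotient of $\ell^\infty(A)$ by the sequences $(a_n)$ with $\lim_\omega\sup_{\tau\in T(A)}\tau(a_n^*a_n)=0$. It does not change if $A$ is replaced by its uniform tracial completion.

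\begin{thms}[\cite{oai2}]\label{gamma}
Let $A$ be a simple separable unital infinite-dimensional nuclear stably finite C$^*$-algebra. If $A^\omega$ has real rank zero, then $A$ has uniform property $\Gamma$.
\end{thms}

The hypothesis holds in stable rank one by work of Fu \cite{fu}. We include the short proof which thin elements provide.

\begin{lms}\label{rrzero}
If $A\in\mathcal{S}$ is simple and has a trace, then $A^\omega$ has real rank zero.
\end{lms}

\begin{proof}
Let $h\in A$ be self-adjoint and let $\delta,\varepsilon>0$. We first find a positive contraction $p$ in $D=\overline{h_+Ah_+}$ such that
\[
\|(1-p)(h-\delta)_+\|<\varepsilon\qquad\text{and}\qquad\tau(p-p^2)<\varepsilon\quad\text{for all }\tau\in T(A).
\]
If $D$ is zero or unital, take its unit. Otherwise $0$ is an accumulation point of the spectrum of $h_+$, so $[(h-\delta/4)_+]\prec[h_+]$ by simplicity. Lemma \ref{dense} gives a thin $z$ with $[(h-\delta/2)_+]\leq z\leq[h_+]$.

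Since $A$ has stable rank one, $z=[b]$ for some $b\in D_+$ (\cite[Theorem 3]{cei}). After conjugating $b$ by a unitary in the unitisation of $D$, we may assume that $(h-\delta)_+\in\overline{bDb}$ (\cite[Proposition 2.4]{r92}). Choose a full $c$ with $nc\leq u$, where $1/n<\varepsilon$. By thinness, $[b]\leq[(b-\eta)_+]+c$ for all small $\eta>0$. So $p=\min\{b/\eta,1\}$ satisfies
\[
\tau(p-p^2)\leq d_\tau(b)-d_\tau((b-\eta)_+)\leq1/n<\varepsilon.
\]
For small $\eta$ it also satisfies the norm condition.

Now let $h\in A^\omega$ be self-adjoint. Apply the above to a representing sequence, with $\delta$ fixed and $\varepsilon\to0$. We obtain a projection $p\in A^\omega$ with $ph_-=0$ and $(1-p)(h-\delta)_+=0$. The self-adjoint element
\[
(h-\delta)_+-h_-+\delta(2p-1)
\]
is invertible and lies within $2\delta$ of $h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tensor}]
The algebra $A$ is nuclear and stably finite, so it has a trace. By Lemma \ref{rrzero} and Theorem \ref{gamma} it has uniform property $\Gamma$, and hence satisfies (M). By Corollary \ref{almostdiv}, $\Cu(B)$ is almost divisible. Proposition \ref{trade} shows that $A\otimes B$ is tracially $\ZZ$-absorbing. Both conclusions follow from the theorems of Hirshberg and Orovitz quoted above.
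\end{proof}

\subsection{Examples}\label{examples}
The algebras (a)--(c) of the introduction are simple and infinite-dimensional. We indicate why they have stable rank one and what the theorems say about them.
\begin{enumerate}
\item[(a)] Stable rank one is proved in \cite{eht}. This class contains the algebras of Villadsen \cite{vil} and Toms \cite{t08}, which fail strict comparison. By Theorem \ref{unique}, each of them admits two unital embeddings of $\ZZ$ which are not approximately unitarily equivalent.
\item[(b)] Stable rank one is proved in \cite{ln}. The crossed products of Giol and Kerr \cite{gk} fail strict comparison, so they too contain $\ZZ$ in inequivalent ways. By Theorem \ref{tensor}, the tensor product of any two algebras from (a) and (b) is $\ZZ$-stable.
\item[(c)] Stable rank one is proved in \cite{go}. These algebras are not nuclear. Theorem \ref{tensor} still shows that tensoring any algebra from (a) or (b) with one of them produces strict comparison.
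\end{enumerate}
The same conclusions about existence of embeddings and about tensor products hold for all nonzero unital corners of matrix algebras over these examples, since such corners are again simple members of $\mathcal{S}$.

\section{Concluding remarks}

Section 4 shows that $V\cup\{0\}$ is the positive cone of an ordered abelian group in which positive elements have refinements and can be divided exactly. The proof of Theorem \ref{unique} identifies the one remaining source of irregularity.

\begin{cors}
An algebra $A\in\mathcal{S}$ has strict comparison of full elements if and only if the Grothendieck group of $V$ is torsion-free.
\end{cors}

\begin{proof}
Torsion-freeness is the assertion of Claim 2 in the proof of Theorem \ref{unique}. That claim follows from uniqueness of embeddings, and hence from strict comparison of full elements. The last paragraph of that proof shows that it implies strict comparison of full elements.
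\end{proof}

Two questions are left open by our method. First, Corollary \ref{almostdiv} covers only full elements, because the proof needs error terms which are full. We do not know whether every algebra of stable rank one without nonzero elementary subquotients is almost divisible. Second, Theorem \ref{tensor} uses stable rank one in both factors: once for property $\Gamma$ and once for divisibility. We do not know whether stable rank one in a single factor is enough.

Finally, Dadarlat and Toms used their theorem to complete the classification of strongly self-absorbing ASH algebras. Our results do not bear on the general form of that problem, which asks whether every strongly self-absorbing C$^*$-algebra satisfies the UCT. They characterise $\ZZ$ in a different way, within a class defined by stable rank alone and with no reference to the UCT.

\begin{thebibliography}{99}

\bibitem{aprt} R. Antoine, F. Perera, L. Robert and H. Thiel, {\it C$^*$-algebras of stable rank one and their Cuntz semigroups}, Duke Math. J. 171 (2022), 33--99.

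\bibitem{aps} R. Antoine, F. Perera and L. Santiago, {\it Pullbacks, $C(X)$-algebras, and their Cuntz semigroup}, J. Funct. Anal. 260 (2011), 2844--2880.

\bibitem{apt} R. Antoine, F. Perera and H. Thiel, {\it Tensor products and regularity properties of Cuntz semigroups}, Mem. Amer. Math. Soc. 251 (2018).

\bibitem{cetw} J. Castillejos, S. Evington, A. Tikuisis and S. White, {\it Uniform property $\Gamma$}, Int. Math. Res. Not. (2022), 9864--9908.

\bibitem{cei} K. Coward, G. A. Elliott and C. Ivanescu, {\it The Cuntz semigroup as an invariant for C$^*$-algebras}, J. Reine Angew. Math. 623 (2008), 161--193.

\bibitem{dhtw} M. Dadarlat, I. Hirshberg, A. S. Toms and W. Winter, {\it The Jiang-Su algebra does not always embed}, Math. Res. Lett. 16 (2009), 23--26.

\bibitem{dt} M. Dadarlat and A. S. Toms, {\it A universal property for the Jiang-Su algebra}, preprint (2007); published as {\it $\ZZ$-stability and infinite tensor powers of C$^*$-algebras}, Adv. Math. 220 (2009), 341--366.

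\bibitem{eht} G. A. Elliott, T. M. Ho and A. S. Toms, {\it A class of simple C$^*$-algebras with stable rank one}, J. Funct. Anal. 256 (2009), 307--322.

\bibitem{en} G. A. Elliott and Z. Niu, {\it The C$^*$-algebra of a minimal homeomorphism of zero mean dimension}, Duke Math. J. 166 (2017), 3569--3594.

\bibitem{er} G. A. Elliott and M. R{\o}rdam, {\it Perturbation of Hausdorff moment sequences, and an application to C$^*$-algebras of real rank zero}, Operator Algebras: The Abel Symposium 2004, Springer, 2006, 97--115.

\bibitem{ehsstw} S. Evington, S. Hua, C. Schafhauser, A. Seth, A. Tikuisis and S. White, {\it Regular simple nuclear C$^*$-algebras}, arXiv:2610.09390.

\bibitem{fu} X. Fu, {\it From stable rank one to real rank zero: a note on tracial approximate oscillation zero}, preprint.

\bibitem{go} M. Gerasimova and D. Osin, {\it On invertible elements in reduced C$^*$-algebras of acylindrically hyperbolic groups}, J. Funct. Anal. 279 (2020), 108689.

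\bibitem{gk} J. Giol and D. Kerr, {\it Subshifts and perforation}, J. Reine Angew. Math. 639 (2010), 107--119.

\bibitem{haa} U. Haagerup, {\it Quasitraces on exact C$^*$-algebras are traces}, C. R. Math. Acad. Sci. Soc. R. Can. 36 (2014), 67--92.

\bibitem{ho} I. Hirshberg and J. Orovitz, {\it Tracially $\ZZ$-absorbing C$^*$-algebras}, J. Funct. Anal. 265 (2013), 765--785.

\bibitem{js} X. Jiang and H. Su, {\it On a simple unital projectionless C$^*$-algebra}, Amer. J. Math. 121 (1999), 359--413.

\bibitem{ln} C. G. Li and Z. Niu, {\it Stable rank of $C(X)\rtimes\Gamma$}, arXiv:2008.03361.

\bibitem{oai1} OpenAI, {\it The Kirchberg--R{\o}rdam character criterion}, preprint (2026), github.com/openai/math.

\bibitem{oai2} OpenAI, {\it Tracial projection methods and uniform property Gamma}, preprint (2026), github.com/openai/math.

\bibitem{opr} E. Ortega, F. Perera and M. R{\o}rdam, {\it The corona factorization property, stability, and the Cuntz semigroup of a C$^*$-algebra}, Int. Math. Res. Not. (2012), 34--66.

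\bibitem{pag} M. Pagliero, {\it Unital embeddings of the Jiang--Su algebra are not unique}, arXiv:2610.02174.

\bibitem{pr} F. Perera and M. R{\o}rdam, {\it AF-embeddings into C$^*$-algebras of real rank zero}, J. Funct. Anal. 217 (2004), 142--170.

\bibitem{pt} F. Perera and A. S. Toms, {\it Recasting the Elliott conjecture}, Math. Ann. 338 (2007), 669--702.

\bibitem{rob} L. Robert, {\it Classification of inductive limits of 1-dimensional NCCW complexes}, Adv. Math. 231 (2012), 2802--2836.

\bibitem{rr} L. Robert and M. R{\o}rdam, {\it Divisibility properties for C$^*$-algebras}, Proc. Lond. Math. Soc. 106 (2013), 1330--1370.

\bibitem{r92} M. R{\o}rdam, {\it On the structure of simple C$^*$-algebras tensored with a UHF-algebra, II}, J. Funct. Anal. 107 (1992), 255--269.

\bibitem{r02} M. R{\o}rdam, {\it Classification of nuclear, simple C$^*$-algebras}, Encyclopaedia Math. Sci. 126, Springer, 2002, 1--145.

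\bibitem{r04} M. R{\o}rdam, {\it The stable and the real rank of $\ZZ$-absorbing C$^*$-algebras}, Internat. J. Math. 15 (2004), 1065--1084.

\bibitem{rw} M. R{\o}rdam and W. Winter, {\it The Jiang-Su algebra revisited}, J. Reine Angew. Math. 642 (2010), 129--155.

\bibitem{th20} H. Thiel, {\it Ranks of operators in simple C$^*$-algebras with stable rank one}, Comm. Math. Phys. 377 (2020), 37--76.

\bibitem{th26} H. Thiel, {\it Ranks of operators and pureness of C$^*$-algebras}, arXiv:2610.06761.

\bibitem{t07} A. S. Toms, {\it Dimension growth for C$^*$-algebras}, Adv. Math. 213 (2007), 820--848.

\bibitem{t08} A. S. Toms, {\it On the classification problem for nuclear C$^*$-algebras}, Ann. of Math. 167 (2008), 1029--1044.

\bibitem{vil} J. Villadsen, {\it Simple C$^*$-algebras with perforation}, J. Funct. Anal. 154 (1998), 110--116.

\end{thebibliography}

\end{document}
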